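\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\bR}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Geodesic and Metric Completeness]
{On the Equivalence of Geodesic and Metric Completeness on Hilbert Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

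\begin{document}

\begin{abstract}
We prove that a Hilbert manifold with a smooth strong Riemannian metric is geodesically complete if and only if it is metrically complete. No hypothesis on curvature, injectivity radius or separability is needed. This part of the Hopf--Rinow theorem has been regarded as false in infinite dimensions since an example of Atkin from 1997. Our theorem contradicts that example and its recent localization by Maier. We also check directly that the model metric, as Maier records it, is metrically complete.

More precisely, from a generic point of an incomplete manifold exactly one unit speed geodesic leaves the manifold at a time equal to the distance to the Cauchy boundary. This yields finite-time breakdown of geodesics for two families of Sobolev metrics on curves, answering questions of Bruveris--M{\o}ller-Andersen and of Bauer--Maor--Michor. The word generic cannot be omitted: we construct an incomplete metric on Hilbert space whose exponential map is globally defined at every point of a dense subspace.
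\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Context}

The Hopf--Rinow theorem~\cite{HR} makes two assertions about a connected Riemannian manifold of finite dimension. First, geodesic completeness is equivalent to metric completeness. Second, on a complete manifold the distance between any two points is attained by a geodesic. The classical proof of both uses the compactness of small spheres, which is lost on a Hilbert manifold.

The fate of the second assertion is well understood. Grossman~\cite{Gr} found a complete Hilbert manifold with two points joined by no minimizing geodesic, and Atkin~\cite{At75} found one with two points joined by no geodesic at all. Ekeland~\cite{Ek} proved that minimizers nevertheless exist for generic endpoints. Recently Maier~\cite[Theorem~1.1]{Ma} showed, for separable manifolds, that a conformal change restores them for all endpoints.

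As for the first assertion, metric completeness implies geodesic completeness for every strong metric~\cite[VIII, Proposition~6.5]{La}. The converse is known when the sectional curvature is nonpositive or constant; see~\cite[Section~2]{BM}. In general it has been considered false, on the strength of a second construction of Atkin~\cite{At97}. That construction is the standard reference for the failure of the converse~\cite{BBM,BMA,Ma}. It is also the basis of~\cite[Theorem~1.2]{Ma}, which asserts that a conformal change inside any ball can destroy metric completeness while keeping geodesic completeness.

The question matters in applications. On spaces of curves and surfaces the geodesic equation is a nonlinear PDE, and geodesic completeness is global existence for that PDE. Metric incompleteness can be shown by writing down one divergent path of finite length, which need not solve any equation. Bruveris and M{\o}ller-Andersen~\cite[Open Question~6.1]{BMA} and Bauer, Maor and Michor~\cite[Section~1.3]{BMM} exhibited such paths for natural Sobolev metrics and asked whether geodesics break down as well. The former cite~\cite{At97} as the reason why this does not follow.

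\subsection*{Main results}

A Riemannian metric on a Hilbert manifold is \emph{strong} if it defines the topology of each tangent space. Our first result is that, for such metrics, the first assertion of the Hopf--Rinow theorem is true in every dimension.

\begin{theorem}[Completeness theorem]\label{thm:main}
Let $G$ be a smooth strong Riemannian metric on a connected Hilbert manifold $\cM$, separable or not. The following are equivalent:
\begin{enumerate}
\item $(\cM,G)$ is metrically complete;
\item $(\cM,G)$ is geodesically complete;
\item the set of points $p$ for which $\exp_p$ is defined on all of $T_p\cM$ is not meagre;
\item every minimizing unit speed geodesic $\gamma\colon[0,T)\to\cM$ with $T<\infty$ has a limit in $\cM$ as $t\uparrow T$.
\end{enumerate}
\end{theorem}

Behind this is an exact formula for the time of breakdown. Let $\oM$ be the metric completion of $\cM$, and let $\partial\cM:=\oM\setminus\cM$ be the \emph{Cauchy boundary}. For a unit vector $v$, let $\tau(v)\in(0,\infty]$ be the forward lifespan of the geodesic $\gamma_v$ with initial velocity $v$.

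\begin{theorem}[Shortest escape]\label{thm:escape}
Let $(\cM,G)$ be as in Theorem~\ref{thm:main} and metrically incomplete. There is a dense $G_\delta$ set $\cR\subset\cM$ such that, for every $p\in\cR$,
\[
\min\{\tau(v):v\in T_p\cM,\ |v|=1\}=d(p,\partial\cM)<\infty .
\]
The minimum is attained at exactly one vector $v$, and $\gamma_v$ is minimizing on $[0,\tau(v))$.
\end{theorem}

Both of the questions above are thereby settled: the metrics concerned are geodesically incomplete (Corollary~\ref{cor:sobolev}). We also obtain a comparison principle for global existence. Geodesic completeness passes to every larger strong metric and to every closed submanifold, with no control of derivatives (Corollary~\ref{cor:comparison}).

Theorem~\ref{thm:main} is incompatible with the example of~\cite{At97}, and with Theorem~1.2 and Corollary~4.3 of~\cite{Ma}. We therefore examine the model behind these statements by an independent argument. Proposition~\ref{prop:atkin} shows that the operator inequalities defining it, as recorded in~\cite{Ma}, force its metric to be complete. Thus the divergent curve of finite length used there does not exist. The results on minimizing geodesics in~\cite{At75,Ek,Gr} and~\cite[Theorem~1.1]{Ma} are not affected.

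In finite dimensions, condition (iii) may be replaced by the same condition at a single point. Our last result shows that on a Hilbert manifold even a dense set of points does not suffice. It also gives a valid substitute for~\cite[Theorem~1.2]{Ma} when the background metric is that of Hilbert space.

\begin{theorem}[A dense set does not suffice]\label{thm:dense}
Let $\cH$ be an infinite-dimensional separable real Hilbert space, $W\subset\cH$ an open ball, and $P\subset\cH$ a countable set. There are a dense linear subspace $D\supset P$ and a smooth function
\[
\sigma\colon\cH\longrightarrow(0,1],\qquad \sigma=1\quad\text{on }\cH\setminus W,
\]
such that $\sigma\ip{\cdot}{\cdot}$ is metrically incomplete, while every geodesic of this metric that meets $D$ is defined on all of $\bR$.
\end{theorem}

\subsection*{New mechanisms and proof ideas}

\noindent\emph{Descent to the Cauchy boundary.}
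In de Rham's proof of the Hopf--Rinow theorem~\cite{dR}, one minimizes the distance to a target over a small sphere, moves to the minimum point, and repeats. We take the Cauchy boundary as the target and replace the compactness of the sphere by the following observation. Suppose that $p$ can be approached along directions in which the distance to the target decreases at almost unit rate. Then every almost optimal way of leaving $p$ must almost continue these directions, since otherwise a corner could be cut. By the parallelogram law, minimizing sequences on the sphere are then Cauchy. The hypothesis on $p$ holds generically, by Baire's theorem. It also holds at every later point of an optimal geodesic, because the part already traversed provides the approach. Hence only the starting point has to be generic.

Generic attainment arguments of this kind have a long history. They occur in Stechkin's work on nearest points~\cite{St}, in Ekeland's theorem~\cite{Ek}, in the work of Azagra and Ferrera on distances to closed sets~\cite{AF}, and in Plaut's theorem on geodesics in Alexandrov spaces~\cite{Pl}. Our notion of a straight point is adapted from the proof of Plaut's theorem in~\cite{AKP}. Those results take the completeness of the space as a hypothesis. The new point is that the argument needs only the completeness of each tangent space, so that it can be applied to the missing points of $\cM$.

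\smallskip
\noindent\emph{Monotone momenta.}
For Theorem~\ref{thm:dense} we borrow from~\cite{At97,Ma} the idea of controlling geodesics by the momentum of a skew-adjoint linear vector field. We use infinitely many such fields and a conformal factor that is nondecreasing along each of them. An escaping geodesic must then start with all of these momenta negative, which is impossible at a zero of one of the fields.

\subsection*{Further directions}

\paragraph{\emph{Smooth initial data.}}
For a Sobolev metric, Theorem~\ref{thm:escape} produces breakdown from generic data in the Sobolev class of the metric. Theorem~\ref{thm:dense} shows that no abstract argument can place the data in a given dense subspace. It would be interesting to know whether reparametrization invariance forces breakdown for some $C^\infty$ data.

\paragraph{\emph{Finsler metrics.}}
The parallelogram law enters our proof only through uniform convexity. This suggests a version of Theorem~\ref{thm:main} for Finsler metrics of $W^{k,p}$ type with $1<p<\infty$, where the difficulty would lie in the local theory of geodesics.

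\subsection*{Overview of the article}

Section~\ref{s:prelim} collects the local facts that we use. Section~\ref{s:main} proves Theorems~\ref{thm:main} and~\ref{thm:escape} and derives the applications. Section~\ref{s:dense} proves Theorem~\ref{thm:dense}. Section~\ref{s:atkin} treats the model from~\cite{At97,Ma} and is independent of Sections~\ref{s:main} and~\ref{s:dense}.

\section{Preliminaries: Local Geometry of Strong Metrics}\label{s:prelim}

A Hilbert manifold is a smooth metrizable manifold without boundary, modelled on a nonzero real Hilbert space. In a chart, a smooth strong metric $G$ is given by a field of positive, boundedly invertible operators that is smooth in the operator norm. It has a smooth geodesic spray and hence a smooth exponential map. We write $|v|$ for the $G$-norm of a tangent vector.

Unless stated otherwise, $\cM$ is connected. The distance $d(p,q)$ is the infimum of the lengths of piecewise smooth paths from $p$ to $q$, and $d$ also denotes its extension to $\oM$. The metric is \emph{metrically complete} if $\partial\cM=\emptyset$, and \emph{geodesically complete} if $\tau(v)=\infty$ for all unit vectors $v$. On a disconnected manifold both notions are understood componentwise.

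Apart from the existence of the spray, we quote only the following standard fact.

\begin{proposition}[Normal balls; {\cite[VIII, \S6]{La}, \cite[\S1.9]{Kl}}]\label{prop:normal}
The function $d$ is a metric and induces the topology of $\cM$. For every $p\in\cM$ there is $\delta_p>0$ such that $\exp_p$ maps $\{w\in T_p\cM:|w|<\delta_p\}$ diffeomorphically onto $\{x\in\cM:d(p,x)<\delta_p\}$, and
\[
d(p,\exp_pw)=|w|\qquad(|w|<\delta_p).
\]
\end{proposition}

This follows from the inverse function theorem and the Gauss lemma, and it involves no compactness. We shall never need a uniform lower bound for $\delta_p$.

\begin{lemma}[Local consequences]\label{lem:local}
Let $p\in\cM$.
\begin{enumerate}
\item For each $\varepsilon>0$ there is $\delta\in(0,\delta_p)$ such that
\[
d(\exp_pa,\exp_pb)\le(1+\varepsilon)|a-b|\qquad(|a|,|b|\le\delta).
\]
\item $\cM$ is open in $\oM$.
\item If $v\in T_p\cM$ is a unit vector with $\tau(v)<\infty$, then $\gamma_v(t)$ converges to a point of $\partial\cM$ as $t\uparrow\tau(v)$. In particular, with $d(p,\emptyset):=\infty$, every unit vector $v\in T_p\cM$ satisfies
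\begin{equation}\label{eq:lifespan}
\tau(v)\ge d(p,\partial\cM).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The metric $\exp_p^*G$ is continuous in the operator norm and equals $G_p$ at the origin. On a small ball it is therefore at most $(1+\varepsilon)^2G_p$. Now estimate the length of the image of the segment from $a$ to $b$.

(ii) Choose $\delta<\delta_p/4$ with $\frac14G_p\le\exp_p^*G\le4G_p$ on $\{|w|<4\delta\}$. If $|a|,|b|\le\delta$, then $\exp_pa$ and $\exp_pb$ have distance at most $2\delta$. Every path between them of length less than $3\delta$ stays at distance less than $4\delta$ from $p$. Hence
\[
\tfrac12|a-b|\le d(\exp_pa,\exp_pb)\le2|a-b|,
\]
and the closed ball of radius $\delta$ about $p$ in $\cM$ is complete. A point of $\oM$ at distance less than $\delta$ from $p$ is the limit of a Cauchy sequence in this ball, so it lies in $\cM$.

(iii) The curve $\gamma_v$ is $1$-Lipschitz, so it has a limit $x\in\oM$, and $d(p,x)\le\tau(v)$. Suppose that $x\in\cM$. In a small chart at $x$, the metric is uniformly equivalent to the Hilbert norm and the Christoffel map is bounded. Since $\gamma_v$ has unit speed, its coordinate velocity is bounded near $\tau(v)$, and by the geodesic equation so is its coordinate acceleration. Thus $\dot\gamma_v(t)$ converges in $T\cM$, and local existence continues $\gamma_v$ past $\tau(v)$. This is a contradiction.
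\end{proof}

\section{Geodesics to the Cauchy Boundary and Completeness}\label{s:main}

We deduce Theorems~\ref{thm:main} and~\ref{thm:escape} from a statement about distance functions that assumes no completeness of any kind.

\begin{theorem}[Generic descent]\label{thm:descent}
Let $F\subset\oM$ be a nonempty closed set containing $\partial\cM$. Put
\[
\Omega:=\oM\setminus F\subset\cM,\qquad u:=d(\,\cdot\,,F).
\]
There is a dense $G_\delta$ subset $\cR$ of $\Omega$ such that, for every $p\in\cR$, exactly one unit vector $v\in T_p\cM$ satisfies
\begin{equation}\label{eq:descent}
u(\gamma_v(t))=u(p)-t\qquad(0\le t<u(p)).
\end{equation}
\end{theorem}

The left-hand side of \eqref{eq:descent} is defined, because $\tau(v)\ge d(p,\partial\cM)\ge u(p)$ by \eqref{eq:lifespan}. When $\cM$ is complete and $F$ is a point, Theorem~\ref{thm:descent} is Ekeland's theorem~\cite{Ek}. We first show how it gives the main results.

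\begin{proof}[Proof of Theorem~\ref{thm:escape}]
The set $F:=\partial\cM$ is nonempty by assumption and closed by Lemma~\ref{lem:local}(ii), and $\Omega=\cM$. Let $p\in\cR$ and $v$ be as in Theorem~\ref{thm:descent}. If $\tau(v)>u(p)$, then \eqref{eq:descent} would give $u(\gamma_v(u(p)))=0$, although $u>0$ on $\cM$. Hence $\tau(v)=u(p)$, and by \eqref{eq:lifespan} no unit vector at $p$ has a shorter lifespan. For $s,t\in[0,u(p))$,
\[
|s-t|=|u(\gamma_v(s))-u(\gamma_v(t))|\le d(\gamma_v(s),\gamma_v(t))\le|s-t|,
\]
so $\gamma_v$ is minimizing.

Suppose that $w\in T_p\cM$ is a unit vector with $\tau(w)=u(p)$. By Lemma~\ref{lem:local}(iii), $\gamma_w$ converges to a point of $F$, so $u(\gamma_w(t))\le u(p)-t$. The reverse inequality holds because $u$ is $1$-Lipschitz. Thus $w$ satisfies \eqref{eq:descent}, and $w=v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition (i) implies (ii) by \eqref{eq:lifespan}. It implies (iv) because unit speed curves are Lipschitz. As an open subset of $\oM$, the manifold $\cM$ is a Baire space, so (ii) implies (iii). If (i) fails, then by Theorem~\ref{thm:escape} the set in (iii) lies in the meagre set $\cM\setminus\cR$. Moreover, the geodesic provided by that theorem violates (iv), by Lemma~\ref{lem:local}(iii). Hence each of (iii) and (iv) implies (i).
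\end{proof}

\subsection{Proof of Theorem~\ref{thm:descent}}

We first identify the set $\cR$. We then find the direction of descent at each of its points, and finally show that the descent continues until $F$ is reached. Throughout, $u$ is $1$-Lipschitz on $\oM$ and positive exactly on $\Omega$.

\subsubsection{Straight points}

For $p\in\Omega$ put $\varrho_p:=\min\{\delta_p,u(p)\}>0$.

\begin{lemma}[Approximate descent]\label{lem:approx}
If $p\in\Omega$ and $0<t<\varrho_p$, then
\[
\inf_{|v|=1}u(\exp_p(tv))=u(p)-t .
\]
\end{lemma}

\begin{proof}
The inequality $\ge$ holds because $u$ is $1$-Lipschitz. For the converse, let $0<\eta<u(p)-t$. Choose $z\in F$ with $d(p,z)<u(p)+\eta$, and then $x\in\cM$ with $d(x,z)<\eta$. We have
\[
t<d(p,x)<u(p)+2\eta .
\]
So there is a path in $\cM$ from $p$ to $x$ of length less than $u(p)+2\eta$, and it contains a point $y$ with $d(p,y)=t$. By Proposition~\ref{prop:normal}, $y=\exp_p(tv)$ for a unit vector $v$. The part of the path before $y$ has length at least $t$. Therefore
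\[
u(y)\le d(y,x)+d(x,z)<u(p)-t+3\eta .\qedhere
\]
\end{proof}

In infinite dimensions this infimum need not be attained. We shall see that it is attained at the following points.

\begin{definition}[Straight points]
A point $p\in\Omega$ is \emph{straight} if
\[
\limsup_{y\to p,\ y\ne p}\frac{u(y)-u(p)}{d(y,p)}=1 .
\]
We denote the set of straight points by $\cR$.
\end{definition}

\begin{lemma}[Straight points are generic]\label{lem:generic}
The set $\cR$ is a dense $G_\delta$ subset of $\Omega$.
\end{lemma}

\begin{proof}
For $n\ge2$, let $\cR_n$ be the set of $p\in\Omega$ for which some $y\in\cM$ satisfies
\[
d(y,p)<\tfrac1n,\qquad u(y)-u(p)>\bigl(1-\tfrac1n\bigr)\,d(y,p).
\]
The second inequality forces $y\ne p$, so $\cR=\bigcap_n\cR_n$. Each $\cR_n$ is open, since the same $y$ serves for all points near $p$.

Let $y\in\Omega$ and $0<t<\min\{\varrho_y,1/n\}$. Lemma~\ref{lem:approx}, applied at $y$, gives a point $p$ with $d(y,p)=t$ and $u(p)<u(y)-(1-1/n)t$. Since $t<u(y)$, this point lies in $\Omega$, and hence in $\cR_n$. As $t$ is arbitrarily small, $\cR_n$ is dense in $\Omega$. Finally, $\Omega$ is open in the complete metric space $\oM$, so Baire's theorem applies.
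\end{proof}

\subsubsection{The direction of descent}

The next lemma takes the place of the compactness of the unit sphere.

\begin{lemma}[No corners]\label{lem:corner}
Let $p\in\Omega$. Suppose that positive numbers $t_k\to0$ and unit vectors $w_k\in T_p\cM$ satisfy
\begin{equation}\label{eq:incoming}
\frac{u(\exp_p(-t_kw_k))-u(p)}{t_k}\longrightarrow1 .
\end{equation}
Then $(w_k)$ converges in norm to a unit vector $v$. For every $s\in(0,\varrho_p)$, this vector satisfies
\begin{equation}\label{eq:outgoing}
u(\exp_p(sv))=u(p)-s,
\end{equation}
and no other unit vector does.
\end{lemma}

\begin{proof}
Fix $s\in(0,\varrho_p)$. Let $(v_n)$ be any sequence of unit vectors with
\[
\eta_n:=u(\exp_p(sv_n))-u(p)+s\longrightarrow0 .
\]
Such sequences exist by Lemma~\ref{lem:approx}. For $0<t\le s$, the points $\exp_p(tv_n)$ and $\exp_p(sv_n)$ have distance at most $s-t$. Hence
\begin{equation}\label{eq:allscales}
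u(\exp_p(tv_n))\le u(p)-t+\eta_n\qquad(0<t\le s).
\end{equation}

Let $\varepsilon\in(0,1)$, and let $\delta$ be given by Lemma~\ref{lem:local}(i). For all large $k$ we have $t_k\le\min\{s,\delta\}$ and
\[
u(\exp_p(-t_kw_k))\ge u(p)+(1-\varepsilon)t_k .
\]
Fix such a $k$. Subtracting \eqref{eq:allscales} with $t=t_k$, we obtain for every $n$
\begin{align*}
(2-\varepsilon)t_k-\eta_n
&\le u(\exp_p(-t_kw_k))-u(\exp_p(t_kv_n))\\
&\le d\bigl(\exp_p(-t_kw_k),\exp_p(t_kv_n)\bigr)\\
&\le(1+\varepsilon)\,t_k\,|v_n+w_k| .
\end{align*}
Letting $n\to\infty$ with $k$ fixed gives
\[
\liminf_{n\to\infty}|v_n+w_k|\ge\frac{2-\varepsilon}{1+\varepsilon}\ge2-3\varepsilon .
\]
By the parallelogram law, $|v_n-w_k|^2=4-|v_n+w_k|^2\le4\,(2-|v_n+w_k|)$. Therefore
\begin{equation}\label{eq:cauchy}
\limsup_{n\to\infty}|v_n-w_k|^2\le12\varepsilon\qquad\text{for all large }k .
\end{equation}

It follows that $\limsup_{m,n\to\infty}|v_m-v_n|\le2\sqrt{12\varepsilon}$. Since $\varepsilon$ is arbitrary, $(v_n)$ is a Cauchy sequence. The metric is strong, so $(T_p\cM,G_p)$ is complete and $v_n$ converges to a unit vector $v$. By continuity, $v$ satisfies \eqref{eq:outgoing}.

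Now \eqref{eq:cauchy} reads $|v-w_k|^2\le12\varepsilon$ for all large $k$. Thus $w_k\to v$, and in particular $v$ depends neither on $s$ nor on the sequence $(v_n)$. If a unit vector $v'$ satisfies \eqref{eq:outgoing}, we may take $v_n=v'$ for all $n$, and we conclude that $v'=v$.
\end{proof}

\subsubsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
By Lemma~\ref{lem:generic}, it suffices to consider a straight point $p$. Choose $y_k\to p$ realizing the upper limit in the definition. By Proposition~\ref{prop:normal}, for large $k$ we can write $y_k=\exp_p(-t_kw_k)$ with $t_k=d(y_k,p)$ and $|w_k|=1$. Then \eqref{eq:incoming} holds. Let $v$ be the vector given by Lemma~\ref{lem:corner}. By that lemma, no other unit vector can satisfy \eqref{eq:descent}.

Put $\gamma:=\gamma_v$. The function
\[
g(t):=u(\gamma(t))-u(p)+t,\qquad 0\le t<u(p),
\]
is continuous and nondecreasing, because $u\circ\gamma$ is $1$-Lipschitz. By \eqref{eq:outgoing} it vanishes on $[0,\varrho_p)$. Suppose that it does not vanish identically. Then its zero set is an interval $[0,T]$ with $0<T<u(p)$.

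Set $q:=\gamma(T)$ and $w:=\dot\gamma(T)$. We have $u(q)=u(p)-T>0$, so $q\in\Omega$. For $0<t\le T$,
\[
u(\exp_q(-tw))=u(\gamma(T-t))=u(q)+t .
\]
Thus \eqref{eq:incoming} holds at $q$ for the constant sequence $w_k=w$. Lemma~\ref{lem:corner} gives
\[
u(\gamma(T+s))=u(\exp_q(sw))=u(q)-s\qquad(0<s<\varrho_q).
\]
So $g$ has zeros beyond $T$, a contradiction. This proves \eqref{eq:descent}.
\end{proof}

\begin{remark}[Weak metrics]
The metric has to be strong. The constant weak metric $\sum_n n^{-2}\,dx_n^2$ on $\ell^2$ is metrically incomplete, and its geodesics are straight lines defined for all time.
\end{remark}

\subsection{Consequences}

\begin{corollary}[Comparison principle]\label{cor:comparison}
Let $(\cM,G)$ and $(\cM',G')$ be connected Hilbert manifolds with smooth strong metrics. Let $f\colon\cM'\to\cM$ be a smooth embedding with closed image, and suppose that $f^*G\le CG'$ for a constant $C$. If $G$ is geodesically complete, then so is $G'$. In particular, geodesic completeness is invariant under bi-Lipschitz changes of the metric.
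\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, $G$ is metrically complete. The map $f$ is Lipschitz, so it sends a Cauchy sequence of $\cM'$ to a convergent sequence, whose limit lies in $f(\cM')$. Since $f$ is a homeomorphism onto its image, the original sequence converges. Hence $G'$ is metrically complete, and so geodesically complete.
\end{proof}

We turn to the two questions from the introduction. Write $\cI^n$ for a manifold of immersed curves of Sobolev class $H^n$. For such a curve $c$, let $\ell_c$ be its length, $ds$ its arc length measure, and $\nabla_s$ the covariant derivative with respect to arc length.

\begin{corollary}[Breakdown for Sobolev metrics]\label{cor:sobolev}
The following metrics are geodesically incomplete.
\begin{enumerate}
\item The constant coefficient metrics
\[
G_c(h,h)=\sum_{i=0}^na_i\int_0^{2\pi}|\nabla_s^ih|^2\,ds
\qquad\text{on }\cI^n([0,2\pi],\cN).
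\]
Here $n\ge2$, $a_i\ge0$, $a_0,a_n>0$, and $\cN$ is a complete finite-dimensional Riemannian manifold of bounded geometry.
\item The length-weighted metrics
\[
G_c(h,h)=\int_{S^1}\bigl(\ell_c^{-3}|h|^2+\ell_c^{\alpha}\,|\nabla_s^2h|^2\bigr)\,ds
\qquad\text{on }\cI^2(S^1,\bR^m),
\]
where $m\ge2$ and $\alpha\ne1$.
\end{enumerate}
In each metrically incomplete component, a generic curve is the starting point of a geodesic that ceases to exist in finite time.
\end{corollary}

\begin{proof}
These metrics are smooth and strong by~\cite[Section~3]{BMM}. By Theorem~\ref{thm:escape}, it suffices to know that they are metrically incomplete. For (ii) this is~\cite[Proposition~5.1]{BMA}.

For (i) we recall the shrinking argument from~\cite{BMM}. Let $\xi$ be a unit speed geodesic of $\cN$, and put $c_b(\theta):=\xi(b\theta)$ for $0<b\le1$. Then $\partial_bc_b=\theta\,\dot\xi(b\theta)$ and $\nabla_s\partial_bc_b=b^{-1}\dot\xi(b\theta)$, and all higher derivatives vanish. Since $ds=b\,d\theta$,
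\[
G_{c_b}(\partial_bc_b,\partial_bc_b)=\tfrac13(2\pi)^3a_0\,b+2\pi a_1\,b^{-1}.
\]
The square root of this expression is integrable on $(0,1]$, so the path $b\mapsto c_b$ has finite length. It has no limit among immersions, because $\ell_{c_b}\to0$ as $b\downarrow0$.
\end{proof}

\section{Geodesic Completeness at a Dense Set of Points}\label{s:dense}

This section proves Theorem~\ref{thm:dense}. Here $\|\cdot\|$ denotes a Hilbert norm or an operator norm. We first construct a pair of operators, then the conformal factor, and then study its geodesics.

\subsection{A positive commutator}

Let $E:=\ell^2$, with standard basis $e_1,e_2,\dots$.

\begin{lemma}[Operator data]\label{lem:operators}
There are a bounded self-adjoint operator $A\ge0$ and a bounded skew-adjoint operator $S$ on $E$ such that:
\begin{enumerate}
\item $\ip{Ay}{Sy}>0$ and $\ip{Ay}{y}>0$ for all $y\ne0$;
\item there is a piecewise smooth curve $f\colon[1,\infty)\to E$ with $\|f\|\equiv1$ and
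\[
\lim_{s\to\infty}\ip{Af(s)}{f(s)}=0,\qquad
\int_1^\infty\ip{Af}{f}^{1/2}\,\|\dot f\|\,ds<\infty .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be the weighted shift $Ue_n:=\sqrt{1-2^{-n}}\,e_{n+1}$. Then $(U^*U-UU^*)e_n=2^{-n}e_n$. Put
\[
\lambda:=\inf_{\|y\|=1}\ip{(U+U^*)y}{y},\qquad A:=U+U^*-\lambda,\qquad S:=U-U^* .
\]
Since $\ip{y}{Sy}=0$, every $y\ne0$ satisfies
\[
\ip{Ay}{Sy}=\|Uy\|^2-\|U^*y\|^2=\sum_n2^{-n}y_n^2>0 .
\]
In particular the nonnegative operator $A$ is injective. This proves (i).

By the choice of $\lambda$ there are unit vectors $f_j$ with $\|A^{1/2}f_j\|\le2^{-j}$. After changing signs, we may assume that $\ip{f_j}{f_{j+1}}\ge0$. On $[j,j+1]$, let $f$ run at constant speed along the shorter great circle arc from $f_j$ to $f_{j+1}$. There $\|\dot f\|\le\pi/2$, and $f(s)$ is a combination of $f_j$ and $f_{j+1}$ with coefficients in $[0,1]$. Hence $\|A^{1/2}f(s)\|\le2^{1-j}$, and (ii) follows.
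\end{proof}

\subsection{Construction of the conformal factor}

Let $D$ be the linear span of a countable dense subset of $\cH$ that contains $P$ and the centre of $W$. Translation by this centre and dilations preserve $D$, so we may assume that $W$ is the open unit ball. The Gram--Schmidt process gives an orthonormal basis of $\cH$ whose linear span is $D$. Splitting this basis into infinitely many infinite subsets, we identify
\[
\cH=E\oplus E\oplus\cdots,\qquad x=(x_1,x_2,\dots),
\]
in such a way that each $x\in D$ has only finitely many nonzero components $x_k$.

Define
\[
V(x):=\sum_{k=1}^\infty\Bigl[\bigl(\|x_k\|^2-4^{-k}\bigr)^2+\ip{Ax_k}{x_k}\Bigr].
\]
This is a continuous polynomial of degree four on $\cH$, and hence smooth. By Lemma~\ref{lem:operators}(i), every summand is positive.

Choose a smooth function $\psi\colon\bR\to[0,1]$ with $\psi=0$ on $(-\infty,\frac12]$ and $\psi=1$ on $[1,\infty)$. Choose a smooth nondecreasing function $\varphi\colon(0,\infty)\to(0,1]$ with $\varphi(s)=s$ for $s\le\frac12$ and $\varphi(s)=1$ for $s\ge1$. Set
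\[
\sigma(x):=\varphi\bigl(V(x)+\psi(\|x\|^2)\bigr).
\]
Then $\sigma\colon\cH\to(0,1]$ is smooth and equals $1$ outside $W$. Let $Y_k$ be the skew-adjoint operator on $\cH$ that acts as $S$ on the $k$-th summand and as zero on the others.

\begin{lemma}[Monotonicity]\label{lem:monotone}
For all $k$ and all $x\in\cH$ one has $d\sigma_x(Y_kx)\ge0$. The inequality is strict if $\sigma(x)<16^{-k}$.
\end{lemma}

\begin{proof}
The flow of $Y_k$ preserves the norm of every component. Hence
\[
d\sigma_x(Y_kx)=2\,\varphi'\bigl(V(x)+\psi(\|x\|^2)\bigr)\,\ip{Ax_k}{Sx_k}\ge0 .
\]
If $\sigma(x)<16^{-k}$, then the argument of $\varphi$ is less than $\frac12$ and equals $\sigma(x)$. So $\varphi'=1$ there, and $V(x)<16^{-k}$. The last inequality forces $x_k\ne0$, and Lemma~\ref{lem:operators}(i) gives strictness.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
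\emph{Metric incompleteness.}
With $f$ from Lemma~\ref{lem:operators}(ii), put $\beta(s):=(2^{-k}f(s))_{k\ge1}$. Then
\[
\|\beta\|^2=\tfrac13,\qquad\|\dot\beta\|^2=\tfrac13\|\dot f\|^2,\qquad V(\beta)=\tfrac13\ip{Af}{f}.
\]
Since $\varphi(s)\le2s$, we have $\sigma(\beta)\le\ip{Af}{f}$. Thus $\beta$ has finite length for $\sigma\ip{\cdot}{\cdot}$, and $(\beta(j))_j$ is a Cauchy sequence for this metric. It has no limit, because $\sigma(\beta(j))\to0$ while $\sigma$ is continuous and positive.

\smallskip
\noindent\emph{Geodesics through $D$.}
Let $p\in D$, and choose $k$ with $p_k=0$. Suppose that a unit speed geodesic $\gamma$ with $\gamma(0)=p$ has finite lifespan $T$. Unit speed means that $\sigma(\gamma)\|\dot\gamma\|^2=1$. If $\sigma\circ\gamma$ had a positive lower bound, then $\gamma$ would converge in $\cH$, contrary to Lemma~\ref{lem:local}(iii). So there are $t_n\uparrow T$ with $\sigma(\gamma(t_n))\to0$.

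Consider the momentum $J:=\sigma(\gamma)\ip{\dot\gamma}{Y_k\gamma}$. The geodesic equation is
\[
\frac{d}{dt}\bigl(\sigma(\gamma)\dot\gamma\bigr)=\tfrac12\|\dot\gamma\|^2\,\nabla\sigma(\gamma).
\]
Since $Y_k$ is skew-adjoint, it gives
\[
\dot J=\tfrac12\|\dot\gamma\|^2\,d\sigma_\gamma(Y_k\gamma).
\]
By Lemma~\ref{lem:monotone}, $J$ is nondecreasing and $\dot J(t_n)>0$ for large $n$. Moreover $J(0)=0$, because $Y_kp=0$. Hence $J$ has a positive lower bound near $T$. On the other hand, $\gamma(t_n)\in W$ for large $n$, and so
\[
|J(t_n)|\le\sqrt{\sigma(\gamma(t_n))}\;\|S\|\longrightarrow0 .
\]
This contradiction shows that every geodesic starting at $p$ exists for all positive times. Reversing the initial velocity gives all negative times.
\end{proof}

\begin{remark}
The proof applies to all $p$ with at least one vanishing component. These points form a meagre set, as Theorem~\ref{thm:main} requires.
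\end{remark}

\section{Metric Completeness of the Atkin Model}\label{s:atkin}

We take the model in the form given in~\cite[Section~4.2.2]{Ma}, where it is attributed to~\cite[(3.1), (4.6) and Proposition~5.21]{At97}. It consists of bounded nonnegative self-adjoint operators $A,C,Z$ and a bounded skew-adjoint operator $S$ on a real Hilbert space. With $[A,S]:=AS-SA$, they are required to satisfy
\begin{equation}\label{eq:relations}
\eta_0C\le[A,S],\qquad[C,S]\le\eta_1[A,S]+\nu_1A
\end{equation}
for some positive constants $\eta_0,\eta_1,\nu_1$. The metric is $\rho\ip{\cdot}{\cdot}$, where
\[
\rho(x):=\frac{\ip{Ax}{x}+\exp(-\ip{Cx}{x})}{\Psi(\ip{Zx}{x})},\qquad
\Psi(r):=(e^e+r)\log^2(e^e+r).
\]
For this metric to be incomplete, the numerator must take arbitrarily small values. So $\ip{Ax}{x}$ must be small at points where $\ip{Cx}{x}$ is large. The relations \eqref{eq:relations} exclude this.

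\begin{proposition}[The model is complete]\label{prop:atkin}
The relations \eqref{eq:relations} imply
\[
C\le\kappa A,\qquad\kappa:=\eta_0^{-1}+\eta_1+\nu_1 .
\]
Consequently $\rho\ip{\cdot}{\cdot}$ is metrically complete.
\end{proposition}

\begin{proof}
Fix $x$, and put
\[
a(s):=\ip{Ae^{sS}x}{e^{sS}x},\qquad c(s):=\ip{Ce^{sS}x}{e^{sS}x}.
\]
Both functions are nonnegative, and \eqref{eq:relations} gives
\[
\eta_0c\le a',\qquad c'\le\eta_1a'+\nu_1a .
\]
In particular $a$ is nondecreasing. Integrating the first inequality over $[-1,0]$, we find $s\in[-1,0]$ with $c(s)\le a(0)/\eta_0$. Integrating the second over $[s,0]$ then gives
\[
c(0)\le c(s)+\eta_1a(0)+\nu_1a(0)\le\kappa\,a(0).
\]
This is the inequality $C\le\kappa A$.

The numerator of $\rho$ is therefore at least $\mu:=\inf_{t\ge0}(t/\kappa+e^{-t})>0$. With $b:=\|Z\|+1$, we obtain
\[
\rho(x)\ge\frac{\mu}{\Psi(b\|x\|^2)},\qquad\text{and}\qquad
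\int_0^\infty\frac{dr}{\sqrt{\Psi(br^2)}}=\infty ,
\]
because the integrand is comparable to $1/(r\log r)$ at infinity. Hence every metric ball is bounded in norm, and $\rho$ has a positive lower bound on it. A Cauchy sequence, together with almost minimizing paths between its terms, lies in one metric ball. It is therefore Cauchy in norm, and it converges.
\end{proof}

\begin{remark}[Relation to the earlier constructions]
Taking $Z$ to be a multiple of the identity covers the radialized metric of~\cite[Lemma~4.8]{Ma}. The curve asserted in part \textup{(i)} of that lemma thus cannot exist, and it is the only source of metric incompleteness in the proof of~\cite[Theorem~1.2]{Ma}. Proposition~\ref{prop:atkin} concerns the relations as quoted in~\cite{Ma}; we do not locate the faulty step inside~\cite{At97}. Theorem~\ref{thm:main} rules out a geodesically complete, metrically incomplete strong metric however it is constructed.
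\end{remark}

\end{document}
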